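\documentclass{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{appthm}{Theorem}
\renewcommand{\theappthm}{\Alph{appthm}}

\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{remark}[proposition]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\begin{document}

\title{Spin doubling and the asymptotic existence of Hadamard matrices \\ \vspace{.35cm}
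{\large With an appendix on Hadamard orders and maximal determinants}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We apply a doubling step, similar to the one that produces generalized spin representations, to matrices of Laurent polynomials and deduce that a Hadamard matrix of order $2^tq$ exists for all positive integers $q$ and $t$ with $t\geq C\cdot 8^{\log^*q}$. Here $C$ is an absolute constant and $\log^*$ is the iterated logarithm. Earlier bounds valid for all $q$ were linear in $\log q$. The appendix draws consequences for the distribution of Hadamard orders and for the maximal determinant problem.
\end{abstract}

\section{Introduction}

A Hadamard matrix of order $N$ is an $N\times N$ matrix with entries $\pm1$ and pairwise orthogonal rows. Hadamard's conjecture predicts that one exists whenever $4$ divides $N$. For fifty years, progress towards a statement about all orders has been measured by the least exponent $t(q)$ for which $2^{t(q)}q$ is the order of a Hadamard matrix; the conjecture says that $t(q)\leq2$. Seberry \cite{Seberry} proved a bound of the form
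\begin{equation}\label{linear}
t(q)\leq b\log_2q+O(1)
\end{equation}
with $b=2$. The coefficient was lowered to $\frac23$ by Craigen \cite{Craigen}, to $\frac38$ by Craigen, Holzmann and Kharaghani \cite{CHK}, to $\frac15$ by Livinskyi \cite{Livinskyi}, and to $\frac3{20}$ by Du and Jiang \cite{DuJiang}. The last of these is the best bound for all $q$ that is known to us. De Launey \cite{deLauney} showed that every $b>0$ is admissible for a set of odd $q$ of positive density, which leaves the problem of whether every $b>0$ is admissible for all $q$.

\medskip
The present article solves this problem and removes the logarithmic growth altogether. We prove (Theorem~\ref{main}) that
\[ t(q)\leq C\cdot8^{\log^*q}\qquad\text{for all }q\geq1, \]
where $\log^*q$ counts how often one has to apply $\log_2$ to $q$ in order to reach a number $\leq1$. Thus $t(q)$ is eventually smaller than $\log\log q$, than $\log\log\log q$, and than every further iterate. The matrices come from binary complete complementary codes (Definition~\ref{code}), which we show to exist in every length $q$ with only $2^{O(8^{\log^*q})}$ rows.

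\medskip
We use anticommuting operators, as does the construction of generalized spin representations by Hainke, K\"ohl and Levy \cite{HKL}. They adjoin one operator at a time, doubling the space and twisting the second copy so that the new operator anticommutes with prescribed old ones. Since anticommuting operators have additive squares, a similar step can be used to add the lengths of two codes. Writing $\LL_t$ for the set of lengths of codes with $2^t$ rows, we obtain the following rules for $t\geq1$ and $a,b\in\LL_t$:
\begin{enumerate}
\item[(i)] $2a\in\LL_t$,
\item[(ii)] $2^tab\in\LL_t$,
\item[(iii)] $a+b\in\LL_{2t+1}$.
\end{enumerate}
Rules (i) and (ii) are known. The use of anticommutation to combine complementary sequences is also classical, see \cite{GeramitaSeberry} and above all \cite{Craigen}, which is the closest earlier work. The point of (iii) is that its inputs are arbitrary codes and its output is again a code (Theorem~\ref{sum}). Sums and products can therefore be nested, and products do not increase $t$. By a theorem of Drappeau and Shao \cite{DS}, every large integer is a sum of three products of very small integers, and this drives a rapid induction. The powers of $2$ that accumulate in (ii) are an obstacle, which we overcome by a $2$-adic product expansion (Lemma~\ref{twoadic}).

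\medskip
We do not prove that $t(q)$ is bounded, let alone Hadamard's conjecture. Nor do we compute $C$, so that no new matrices of small order are claimed.

\section{Preliminaries}

This section fixes notation and records what we take from the literature. All logarithms are to base $2$, and $\log^{(j)}$ is the $j$-fold iterate of $\log$. Put $\kappa_0:=1$ and $\kappa_{k+1}:=2^{\kappa_k}$, so that $\log^*x$ is the least $k\geq0$ with $x\leq\kappa_k$.

\subsection{Complete complementary codes}

Let $R:=\ZZ[z,z^{-1}]$. For a matrix $P=P(z)$ over $R$ write $P^*:=P(z^{-1})^T$. A square matrix $P$ has \textbf{weight} $\alpha>0$ if $PP^*=\alpha\cdot\id$. In that case $P$ is invertible over the field of fractions of $R$, whence also $P^*P=\alpha\cdot\id$. Weights are multiplicative under matrix products and Kronecker products. They are unchanged by a substitution $z\mapsto z^m$.

A \textbf{sign polynomial on} an interval $[u,v)$ with integer endpoints is an element $\sum_{u\leq j<v}\pm z^j$ of $R$, the signs being arbitrary.

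\begin{definition}\label{code}
A binary complete complementary code, or simply a \textbf{code}, of \textbf{size} $K$ and \textbf{length} $n\geq1$ is a $K\times K$ matrix of weight $Kn$ whose entries are sign polynomials on $[0,n)$. For $t\geq0$ let $\LL_t$ consist of $0$ and of the lengths of all codes of size $2^t$.
\end{definition}

These objects go back to \cite{TsengLiu} and \cite{SuehiroHatori}; for the formulation in terms of polynomial matrices see \cite{Das}. The codes of length $1$ are the Hadamard matrices. In particular $1\in\LL_t$ for all $t$, as is shown by the Kronecker powers of
\[ H_2:=\begin{pmatrix}1&1\\1&-1\end{pmatrix}. \]
Replacing a code $A$ by $A\otimes H_2$ shows that $\LL_t\subseteq\LL_{t+1}$. We use these two facts without further comment.

\begin{lemma}\label{circulant}
A code of size $K$ and length $n$ yields a Hadamard matrix of order $Kn$ which is a $K\times K$ array of circulant blocks.
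\end{lemma}

\begin{proof}
Substitute for $z$ the permutation matrix $S$ of an $n$-cycle. A sign polynomial on $[0,n)$ becomes a circulant matrix with entries $\pm1$. As $S^{-1}=S^T$, the identity $AA^*=Kn\cdot\id$ becomes $A(S)A(S)^T=Kn\cdot\id$.
\end{proof}

\subsection{Generalized spin representations}\label{spin}

Given a graph, a generalized spin representation amounts to a family of operators $A_i$, indexed by the vertices, such that $A_i^2=-\frac14\id$ and such that $A_i$, $A_j$ anticommute along edges and commute otherwise \cite[Remark~3.7]{HKL}. Such families are built by induction in \cite[Theorem~3.9]{HKL}. In terms of real skew-symmetric matrices, the inductive step replaces the operator $A_i$ of a neighbour of the new vertex by the first of the two matrices
\begin{equation}\label{hkl}
\begin{pmatrix}A_i&0\\0&-A_i\end{pmatrix},\qquad\frac12\begin{pmatrix}0&\id\\-\id&0\end{pmatrix},
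\end{equation}
and assigns the second one to the new vertex. The remaining operators are repeated along the diagonal. Observe that $-A_i=A_i^T$ here. Reading the sign change as an adjoint shows the resemblance to the step used for codes in Section~\ref{pairs}.

\subsection{Smooth numbers}

A positive integer is \textbf{$Y$-smooth} if none of its prime factors exceeds $Y$. The following is the only deep result used in the proof of our main theorem.

\begin{theorem}[{Drappeau--Shao \cite[Theorem~2.4]{DS}}]\label{smooth}
There are constants $c\geq1$ and $N_0\geq2$ such that every integer $N\geq N_0$ is a sum of three $(\log N)^c$-smooth positive integers.
\end{theorem}

This is the case of first powers and three summands in their solution of Waring's problem with smooth numbers, which gives an asymptotic formula with positive main term for the number of representations. It builds on work of Harper \cite{Harper}. The constants $c$ and $N_0$ are fixed from now on.

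\section{Some closure properties of the sets $\LL_t$}

\subsection{Products}

The next lemma is the standard way of composing codes by means of delays, cf.\ \cite{SuehiroHatori}, \cite{Das}. We include the short proof.

\begin{lemma}\label{product}
Let $t\geq1$ and $a,b\in\LL_t$. Then
\begin{enumerate}
\item $2a\in\LL_t$, and
\item $2^tab\in\LL_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $a,b\geq1$. Let $A$, $B$ be codes of size $K=2^t$ and of lengths $a$, $b$.

For (a), multiply $A$ from the right by the matrix $\begin{pmatrix}1&1\\z^a&-z^a\end{pmatrix}\otimes\id_{K/2}$ of weight $2$. The product has weight $2Ka$. Each of its entries has the form $f\pm z^ag$ with entries $f$, $g$ of $A$, and so is a sign polynomial on $[0,2a)$.

For (b), consider
\[ A(z)\cdot\diag\bigl(1,z^a,z^{2a},\ldots,z^{(K-1)a}\bigr)\cdot B(z^{Ka}). \]
This matrix has weight $Ka\cdot Kb=K\cdot Kab$. Its entry in position $(i,j)$ is $\sum_{k=0}^{K-1}A_{ik}(z)z^{ka}B_{kj}(z^{Ka})$, a signed sum of the monomials $z^{u+ak+Kav}$ with $0\leq u<a$, $0\leq k<K$, $0\leq v<b$. These exponents run through $[0,Kab)$ exactly once.
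\end{proof}

\subsection{Spin pairs}\label{pairs}

\begin{definition}
Two square matrices $P$, $Q$ over $R$ of the same size and of weights $\alpha$, $\beta$ form a \textbf{spin pair} if $PQ^*+QP^*=0$.
\end{definition}

If $P^*=-P$ and $Q^*=-Q$, this says that $P$ and $Q$ have scalar squares and anticommute, as do the operators at the ends of an edge in Section~\ref{spin}. For any spin pair the sum $P+Q$ has weight $\alpha+\beta$.

\begin{lemma}[Spin doubling]\label{doubling}
Let $X$, $Y$ be commuting square matrices over $R$ of weights $\alpha$, $\beta$. Then
\[ P:=\begin{pmatrix}X&0\\0&X^*\end{pmatrix},\qquad Q:=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix} \]
form a spin pair of weights $\alpha$, $\beta$. Consequently $\begin{pmatrix}X&Y\\-Y^*&X^*\end{pmatrix}$ has weight $\alpha+\beta$.
\end{lemma}

\begin{proof}
The weights of $P$ and $Q$ are clear. Moreover,
\[ PQ^*+QP^*=\begin{pmatrix}0&YX-XY\\X^*Y^*-Y^*X^*&0\end{pmatrix}=0. \qedhere \]
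\end{proof}

For $X=A_i$ and $Y=\frac12\id$ the formulas for $P$ and $Q$ reduce to (\ref{hkl}).

\begin{example}
Take $X=1$ and $Y=z$. Multiplying the second row of the resulting matrix by $z$, and the whole matrix from the right by $H_2$, we arrive at
\[ \begin{pmatrix}1+z&1-z\\-1+z&-1-z\end{pmatrix}. \]
This is a code of size $2$ and length $2=1+1$.
\end{example}

\subsection{Sums}

Two codes $A$, $B$ will in general not commute. They do so once they are placed on different tensor factors, but most entries of $A\otimes\id$ and $\id\otimes B$ are zero. The following matrix fills in the zeros of both at the same time.

\begin{construction}\label{spreading}
Let $H$ be a Hadamard matrix of order $K$ with rows and columns indexed by $\ZZ/K\ZZ$. Define a matrix $T$ with rows and columns indexed by $(\ZZ/K\ZZ)^2$ via
\[ T_{(h,e),(i,i')}:=\begin{cases}H_{hi},&\text{if }i'=i+e,\\0,&\text{otherwise.}\end{cases} \]
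Rows with different values of $e$ have disjoint supports, and the rows with a fixed value of $e$ form a copy of $H$. Hence $T$ has weight $K$.
\end{construction}

\begin{lemma}\label{spread}
Let $F$ be a $K\times K$ matrix over $R$. Then every entry of $T(F\otimes\id_K)$ and every entry of $T(\id_K\otimes F)$ is, up to sign, an entry of $F$.
\end{lemma}

\begin{proof}
In position $((h,e),(j,j'))$ the two matrices have the entries
\[ \sum_iH_{hi}F_{ij}\delta_{i+e,j'}=H_{h,j'-e}F_{j'-e,j}
\qquad\text{and}\qquad
\sum_iH_{hi}\delta_{ij}F_{i+e,j'}=H_{hj}F_{j+e,j'}. \qedhere \]
\end{proof}

\begin{theorem}\label{sum}
If $a,b\in\LL_t$, then $a+b\in\LL_{2t+1}$.
\end{theorem}

\begin{proof}
We may assume that $a,b\geq1$. Let $A$, $B$ be codes of size $K=2^t$ and of lengths $a$, $b$, and put $n:=a+b$. The matrices
\[ X:=A\otimes\id_K,\qquad Y:=\id_K\otimes z^aB \]
commute and have weights $Ka$ and $Kb$. With $T$ as in Construction~\ref{spreading} let
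\begin{align*}
M&:=\begin{pmatrix}T&0\\0&z^{n-1}T\end{pmatrix}\begin{pmatrix}X&Y\\-Y^*&X^*\end{pmatrix}\begin{pmatrix}\id&\id\\\id&-\id\end{pmatrix}\\
&\phantom{:}=\begin{pmatrix}TX+TY&TX-TY\\z^{n-1}(TX^*-TY^*)&-z^{n-1}(TX^*+TY^*)\end{pmatrix}.
\end{align*}
The size of $M$ is $2K^2=2^{2t+1}$. By Lemma~\ref{doubling} its weight is $K\cdot Kn\cdot2=2K^2n$.

It remains to inspect the entries. Apply Lemma~\ref{spread} to the four matrices $A$, $z^aB$, $z^{n-1}A^*$ and $z^{b-1}B^*$. It shows that the entries of
\[ TX,\qquad TY,\qquad z^{n-1}TX^*,\qquad z^{n-1}TY^* \]
are sign polynomials on
\[ [0,a),\qquad[a,n),\qquad[b,n),\qquad[0,b), \]
respectively. The first two intervals partition $[0,n)$, and so do the last two. Therefore every entry of $M$ is a sign polynomial on $[0,n)$, and $M$ is a code of length $n$.
\end{proof}

\begin{corollary}\label{manysums}
A sum of at most $2^k$ elements of $\LL_t$ lies in $\LL_{2^k(t+1)-1}$. In particular, a sum of four elements of $\LL_t$ lies in $\LL_{4t+3}$, and a sum of $s\geq1$ elements of $\LL_t$ lies in $\LL_{2s(t+1)}$.
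\end{corollary}

\begin{proof}
Pad the sum with zeros and use Theorem~\ref{sum} and induction on $k$. For the last assertion choose $k$ with $s\leq2^k<2s$.
\end{proof}

\section{Codes of arbitrary length}

\begin{definition}
For real $x\geq1$ let $\tau(x)$ be the least integer $t\geq1$ such that $\LL_t$ contains all integers in $[0,x]$.
\end{definition}

Since every positive integer is a sum of ones, $\tau(x)$ is finite by Corollary~\ref{manysums}. The function $\tau$ is non-decreasing, and $t(q)\leq\tau(q)$ by Lemma~\ref{circulant}.

\subsection{A sublogarithmic bound}

Our induction needs a weak estimate to get started. We obtain it from a greedy expansion in two bases, a device that is familiar from computer arithmetic \cite{DJM}.

\begin{proposition}\label{sublog}
One has $\tau(x)=o(\log x)$ as $x\to\infty$.
\end{proposition}

\begin{proof}
As $1,2\in\LL_1$, Theorem~\ref{sum} gives $3\in\LL_3$. By Lemma~\ref{product} the set $\LL_3$ is thus stable under multiplication by $2$ and by $2^3\cdot3=24$. Hence it contains $G:=\{2^i24^j\mid i,j\geq0\}$.

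Fix $0<\epsilon<1$. Because $\log24$ is irrational, there is a $J$ such that the numbers $j\log24$ with $0\leq j\leq J$ meet every arc of length $-\log(1-\epsilon)$ in $\RR/\ZZ$. Put $x_0:=24^J/(1-\epsilon)$. For each integer $n\geq x_0$ we then find $0\leq j\leq J$ and $i\in\ZZ$ with
\[ (1-\epsilon)n\leq2^i24^j\leq n, \]
and $i\geq0$ by the choice of $x_0$. Subtracting this element of $G$ from $n$ leaves a non-negative integer $\leq\epsilon n$.

Starting from $n\leq x$, at most $1+\log x/\log(1/\epsilon)$ such subtractions lead to an integer below $x_0$, which we write as a sum of ones. Corollary~\ref{manysums} now yields
\[ \tau(x)\leq8\left(x_0+1+\frac{\log x}{\log(1/\epsilon)}\right). \]
As $\epsilon$ was arbitrary, the claim follows.
\end{proof}

\begin{remark}
Proposition~\ref{sublog} already shows that every $b>0$ is admissible in (\ref{linear}). This much could also be extracted from the method of \cite{Craigen}, in which the exponent grows linearly with the number of Golay lengths needed to write $q$ as a sum. However, a finitely generated multiplicative semigroup of positive integers has only $(\log x)^{O(1)}$ elements below $x$. Most integers below $x$ therefore require at least a constant times $\log x/\log\log x$ summands from it. To get past this barrier we shall alternate sums and products.
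\end{remark}

\subsection{The inductive step}

Throughout this subsection $L$ is a positive integer and
\[ Y:=L^c,\qquad Z:=2^{(\log L)^2},\qquad t:=\tau(Y). \]
By Proposition~\ref{sublog} we have $t=o(\log L)$. We may and do assume $L$ to be so large that
\begin{gather}
N_0\leq Y\leq Z, \label{L1}\\
16t\leq\log Y, \label{L2}\\
(4t+3)\log L+1\leq\tfrac12(\log L)^2. \label{L3}
\end{gather}
Since $t\geq1$, the last inequality forces $\log L>14$.

\begin{lemma}\label{three}
Let $j$ and $r$ be non-negative integers with $r\leq2^L$ and $r\leq2^{8j}$. Then $2^jr$ is a sum of three elements of $\LL_t$.
\end{lemma}

\begin{proof}
If $r<N_0$, then $r\in\LL_t$ by (\ref{L1}), and $2^jr\in\LL_t$ by Lemma~\ref{product}(a). Otherwise Theorem~\ref{smooth} writes $r$ as a sum of three $Y$-smooth positive integers, because $(\log r)^c\leq Y$. It thus suffices to prove that $2^jr'\in\LL_t$ for each $Y$-smooth $r'\leq2^{8j}$.

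Write $r'=u_1\cdots u_m$ with integers $1\leq u_i\leq Y$ and with $m\geq1$ minimal. Two factors $\leq\sqrt Y$ could be merged, so at least $m-1$ of the factors exceed $\sqrt Y$. Hence $\frac12(m-1)\log Y\leq\log r'\leq8j$, and (\ref{L2}) gives
\[ t(m-1)\leq\frac{16tj}{\log Y}\leq j. \]
All $u_i$ lie in $\LL_t$, so $2^{t(m-1)}r'\in\LL_t$ by Lemma~\ref{product}(b). Lemma~\ref{product}(a) supplies the remaining powers of $2$.
\end{proof}

Lemma~\ref{three} only reaches integers that end in a long string of binary zeros. The next lemma lets us prescribe $v$ binary digits while giving up only $(4t+3)\log v$ of them. It does so by doubling the number of correct digits with each factor of a product.

\begin{lemma}\label{twoadic}
Let $d\geq1$ with $v:=2^d\leq L$, and let $m$ be an odd integer. Then there is an integer $p$ such that
\[ p\equiv m\pmod{2^v},\qquad0<p<2^{2v},\qquad2^{(4t+3)d}p\in\LL_{4t+3}. \]
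\end{lemma}

\begin{proof}
We construct positive integers $p_0,\ldots,p_d$ with $p_i\equiv m\pmod{2^{2^i}}$, beginning with $p_0:=1$. Suppose that $p_i$ has been found for some $i<d$, and write $j:=2^i$. As $p_i$ is odd, there is an integer $0\leq x<2^j$ with $p_ix\equiv(m-p_i)/2^j\pmod{2^j}$. Then
\[ p_{i+1}:=p_i(1+2^jx) \]
is congruent to $m$ modulo $2^{2j}$. Put $p:=p_d$.

The factor $1+2^jx$ is smaller than $2^{2j}$, whence $p<2^{2(1+2+\cdots+2^{d-1})}<2^{2v}$. Since $x<2^j\leq2^L$, Lemma~\ref{three} shows that this factor is a sum of four elements of $\LL_t$. It therefore lies in $\LL_{4t+3}$ by Corollary~\ref{manysums}. Applying Lemma~\ref{product}(b) in $\LL_{4t+3}$ once for each of the $d$ factors gives $2^{(4t+3)d}p\in\LL_{4t+3}$.
\end{proof}

\begin{proposition}\label{step}
For all sufficiently large integers $L$,
\[ \tau(2^L)+1\leq8\left(\tau\bigl(2^{(\log L)^2}\bigr)+1\right). \]
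\end{proposition}

\begin{proof}
Let $t':=\tau(Z)$, so that $t'\geq t$ by (\ref{L1}). We have to show that every integer $n\leq2^L$ lies in $\LL_{8t'+7}$, and may assume that $n>Z$. Thus $\ell:=\log n$ satisfies $(\log L)^2<\ell\leq L$.

Let $v=2^d$ be the power of $2$ with $\ell/8\leq v<\ell/4$. Then $v\leq L$ and $1\leq d\leq\log L$. For $w:=(4t+3)d$ inequality (\ref{L3}) gives
\begin{equation}\label{w}
w+1\leq\tfrac12(\log L)^2<\ell/2.
\end{equation}
Choose the integer $0\leq u<2^{w+1}$ for which $n-u\equiv2^w\pmod{2^{w+1}}$. By (\ref{w}) we have $u\leq Z$ and $u<\sqrt n\leq n/2$. The integer $m:=(n-u)/2^w$ is odd; let $p$ be attached to $m$ and $d$ as in Lemma~\ref{twoadic}. Using (\ref{w}) and $2v<\ell/2$ we find
\[ 2^wp<2^{w+2v}<2^{\ell-1}=n/2. \]
Consequently $n-u-2^wp=2^w(m-p)$ is positive, and it is divisible by $2^{w+v}$. In other words,
\begin{equation}\label{decomposition}
n=\bigl(u+2^{w+v}r\bigr)+2^wp
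\end{equation}
with an integer $0<r\leq n$.

We have $r\leq2^L$ and $r\leq2^\ell\leq2^{8(w+v)}$. By Lemma~\ref{three} the number $2^{w+v}r$ is a sum of three elements of $\LL_t\subseteq\LL_{t'}$. Since also $u\in\LL_{t'}$, the bracket in (\ref{decomposition}) lies in $\LL_{4t'+3}$ by Corollary~\ref{manysums}. So does $2^wp$, by Lemma~\ref{twoadic}. Theorem~\ref{sum} then gives $n\in\LL_{8t'+7}$.
\end{proof}

\subsection{The existence theorem}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that $\tau(q)\leq C\cdot8^{\log^*q}$ for all $q\geq1$. Hence, for all positive integers $q$ and $t$ with $t\geq C\cdot8^{\log^*q}$, there exist
\begin{enumerate}
\item a binary complete complementary code of size $2^t$ and length $q$, and
\item a Hadamard matrix of order $2^tq$, consisting of circulant blocks of order $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $f(k):=\tau(2^{\kappa_k^3})+1$. For $L=\kappa_{k+1}^3$ and $k\geq3$ we have $(\log L)^2=9\kappa_k^2\leq\kappa_k^3$. As $\tau$ is non-decreasing, Proposition~\ref{step} shows that $f(k+1)\leq8f(k)$ for all large $k$. Thus there is a constant $C$ with $f(k)\leq C\cdot8^k$ for all $k\geq0$.

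If $k=\log^*q$, then $q\leq\kappa_k\leq2^{\kappa_k^3}$, and so $\tau(q)\leq C\cdot8^k$. Statement (a) follows because the sets $\LL_t$ increase with $t$, and (b) follows from (a) by Lemma~\ref{circulant}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{sum} remains valid if the coefficients $\pm1$ are replaced by signed commuting variables $\pm x_i$ fixed by $*$, and weights by positive definite diagonal forms in these variables. Let $a_1,\ldots,a_s$ be positive integers with sum $n$, and choose codes $B_i$ of size $2^{\tau(n)}$ and length $a_i$. Adding the matrices $x_iB_i$ as in Corollary~\ref{manysums} and applying the substitution of Lemma~\ref{circulant}, we obtain for each $t\geq2s(\tau(n)+1)$ a matrix $M$ of order $2^tn$ with entries $\pm x_1,\ldots,\pm x_s$ and
\[ MM^T=2^t(a_1x_1^2+\cdots+a_sx_s^2)\cdot\id. \]
This is a full orthogonal design in the sense of \cite{GeramitaSeberry}.
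\end{remark}

\appendix

\section{Hadamard orders and maximal determinants}

Call $N$ a \textbf{Hadamard order} if a Hadamard matrix of order $N$ exists. De Launey and Gordon \cite{deLauneyGordon} proved that there are at least $\frac{x}{\log x}\exp\bigl(c'(\log\log\log x)^2\bigr)$ Hadamard orders up to $x$, for some $c'>0$ and all large $x$. The bounds (\ref{linear}) show that the gaps between Hadamard orders near $x$ are $O(x^{b/(1+b)})$. Theorem~\ref{main} improves both statements.

\begin{appthm}\label{A}
Fix $j\geq1$. For all sufficiently large $x$ there is a power of two $g\leq\log^{(j)}x$ such that every positive multiple of $g$ up to $x$ is a Hadamard order. In particular, there are at least $\lfloor x/\log^{(j)}x\rfloor$ Hadamard orders up to $x$, and one of them exceeds $x-\log^{(j)}x$.
\end{appthm}

Let $D(n)$ be the largest determinant of an $n\times n$ matrix with entries $\pm1$. Hadamard's inequality states that $D(n)\leq n^{n/2}$. It turns out to be nearly sharp in every large order.

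\begin{appthm}\label{B}
Fix $j\geq1$. For all sufficiently large $n$,
\[ D(n)\geq\frac{n^{n/2}}{\log^{(j)}n}. \]
\end{appthm}

The passage from gaps to determinants is provided by the following estimate.

\begin{proposition}[Brent--Osborn--Smith \cite{BOS}]\label{bos}
Let $n\geq4$, let $h$ be the largest Hadamard order with $h\leq n$, and suppose that $d:=n-h\geq1$. Then
\[ \frac{D(n)}{n^{n/2}}\geq\left(\frac2{\pi e}\right)^{d/2}\left(1-d^2\sqrt{\frac\pi{2h}}\right). \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $t:=\lceil C\cdot8^{\log^*x}\rceil$ and $g:=2^t$. By Theorem~\ref{main}, $gq$ is a Hadamard order for every positive integer $q\leq x$.

To bound $g$, put $y:=\log^{(j+1)}x$ and $k:=\log^*y$. For large $x$ we have $\log^*x=k+j+1$ and $y>\kappa_{k-1}$. Since $8^k/\kappa_{k-1}\to0$ as $k\to\infty$, it follows that $t\leq y$ for large $x$. This means that $g\leq\log^{(j)}x$.
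\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $h$ and $d$ be as in Proposition~\ref{bos}. If $d=0$, then $D(n)=n^{n/2}$. Otherwise Theorem~\ref{A} gives $d\leq\log^{(j+2)}n$ for large $n$, so that the last factor in Proposition~\ref{bos} is at least $\frac12$. As $\pi e/2<16$, we conclude that
\[ \frac{D(n)}{n^{n/2}}\geq\frac12\cdot4^{-d}\geq\frac1{2(\log^{(j+1)}n)^2}\geq\frac1{\log^{(j)}n} \]
once $n$ is large enough.
\end{proof}

\end{document}
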